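# An anabelian Frey–Mazur theorem for curves over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a one-variable function field of characteristic zero and let $\ell$ be a prime. We show that a nonisotrivial projective curve of genus $g\ge2$ over $K$ is determined up to $K$-isomorphism by the outer Galois action on one finite metabelian $\ell$-quotient of its geometric fundamental group. The quotient depends only on $g$, $\ell$ and the gonality of $K$, and nothing is assumed about bad reduction. We deduce a uniform finite-level version of the isomorphism form of Grothendieck's anabelian conjecture for all nonisotrivial hyperbolic curves over $K$.

## 1. Introduction

The isogeny theorem recovers an elliptic curve, up to isogeny, from its Tate module. The Frey–Mazur conjecture, which goes back to [Maz78], asserts that torsion of one finite level suffices, and that the same level works for all curves over the given field. Over complex function fields, Bakker and Tsimerman [BT16] proved this for prime levels, with a bound in terms of the gonality. Sajadi [Saj26] treats semistable curves at composite levels and in every characteristic, with a bound in terms of the genus. That work builds on the proof of the geometric torsion conjecture by Looper and Yap [LY26].

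For hyperbolic curves the isogeny theorem is replaced by Grothendieck's anabelian conjecture, whose conclusion is an isomorphism. Over finitely generated fields of characteristic zero it was proved by Tamagawa [Tam97] for affine curves and by Mochizuki [Moc99] in general. There are versions for solvable and metabelian quotients of the fundamental group; see [Moc99, Yam23, Met26]. All these quotients are infinite, and the proofs use the arithmetic of the ground field. Over $\mathbb C$, a nonisotrivial family is determined by its monodromy in the discrete mapping class group [IS88].

We prove the statement that is to Grothendieck's conjecture what Frey–Mazur is to the isogeny theorem. To my knowledge, no level independent of the curves was previously known for projective curves of any genus $g\ge 2$.

Let $k$ be a field of characteristic zero and let $K$ be the function field of a smooth projective geometrically connected curve $B/k$. The *gonality* of $K$ means that of $B_{\bar k}$. Curves over $K$ are smooth and geometrically connected. A curve $X/K$ is *nonisotrivial* if $X_{\bar K}$ cannot be defined over $\bar k$.

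Fix a prime $\ell$, and let $\Pi_X$ be the maximal pro-$\ell$ quotient of $\pi_1(X_{\bar K})$. For a pro-$\ell$ group $P$, let $P^{[n]}$ be the closed subgroup generated by commutators and $\ell^n$-th powers. Put
$$Q_n(X)=\Pi_X\big/\big(\Pi_X^{[n]}\big)^{[n]}.$$
This is a finite metabelian $\ell$-group. An *outer isomorphism* is an isomorphism up to inner automorphisms. The group $G_K=\operatorname{Gal}(\bar K/K)$ acts on the outer isomorphisms $Q_n(X)\to Q_n(Y)$, and the fixed ones are called *equivariant*.

**Theorem 1.1.** *For $g\ge2$ and $d\ge1$ there is an integer $n=n(g,d,\ell)$ such that the following holds whenever $K$ has gonality at most $d$. Let $X,Y$ be projective curves of genus $g$ over $K$, with $X$ nonisotrivial. If there is an equivariant outer isomorphism*
$$Q_n(X)\xrightarrow{\ \sim\ }Q_n(Y),$$
*then $X$ and $Y$ are isomorphic over $K$.*

Deeper quotients allow punctures, and they also recover the given isomorphism. Let $X$ have genus $g$ and $r$ geometric punctures, with $2g-2+r>0$. Set $P_0=\Pi_X$, $P_{m+1}=P_m^{[1]}$ and $R_m(X)=\Pi_X/P_m$. Call an isomorphism $R_m(X)\to R_m(Y)$ *peripheral* if it matches the images of the inertia groups of the punctures on the two sides.

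**Theorem 1.2.** *Given $g,r,d,m$, there is $n=n(g,r,d,m,\ell)\ge m$ such that the following holds whenever $K$ has gonality at most $d$. Let $X,Y$ be hyperbolic curves of type $(g,r)$ over $K$, with $X$ nonisotrivial. For every equivariant peripheral outer isomorphism $R_n(X)\to R_n(Y)$, the induced outer isomorphism $R_m(X)\to R_m(Y)$ comes from a $K$-isomorphism $X\to Y$.*

The constant field may be algebraically closed. Nonisotriviality is then necessary, since constant curves have trivial outer action. The level must depend on $d$, since a finite extension of $K$ trivializes the actions on $Q_n(X)$ and $Q_n(Y)$.

No abelian quotient can replace $Q_n$. Take $X$ of genus two whose Jacobian $J$ has geometric endomorphism ring $\mathbb Z$, and take a prime $q\ne\ell$. After enlarging $K$, the quotient of $J$ by a maximal isotropic subgroup $(\mathbb Z/q^2)^2\subset J[q^2]$ is the Jacobian of a curve $Y\not\simeq X$. The isogeny divided by $q$ identifies the $\ell$-adic Tate modules together with their Weil pairings.

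The levels obtained here are ineffective, and they are powers of one fixed prime. The argument is Hodge-theoretic and gives no result in positive characteristic or over number fields.

### 1.1. Methods of proof

Counterexamples of growing level would give curves of bounded gonality in the moduli space of pairs $(X,Y)$. Over their Zariski closure, these curves lift higher and higher in one tower of finite covers. Our first step shows that this forces part of a variation of Hodge structure to be constant along the curves.

Fix a nonprincipal ultrafilter on $\mathbb N$. "Almost all $j$" means all $j$ in a member of it. A *curve in* an irreducible complex variety $W$ is a morphism $f\colon U\to W$ from a smooth connected curve, and its gonality is that of $\mathbb C(U)$. A sequence of curves $(f_j)$ is *generic* if, for each proper closed $Z\subset W$, almost all $f_j$ have image not contained in $Z$.

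Let $W$ be smooth, and let $\mathbb V$ be a polarized $\mathbb Z$-variation of Hodge structure on $W$ whose monodromy is trivial modulo $3$. The local system $\mathbb V_{\mathbb Q}$ is semisimple, and its isotypic components are subvariations [Del87, Prop. 1.13]. For $w\in W$ and $\varphi\in\mathbb V_w\otimes\mathbb Z_\ell$, let $\mathbb V^\varphi\subset\mathbb V$ be the saturated subvariation spanned by the isotypic components in which $\varphi$ has nonzero projection. Let $W(\varphi,m)$ be the connected component through $\varphi$ of the total space of $\mathbb V/\ell^m$. It is a finite étale cover of $W$.

**Theorem 1.3.** *Let $(f_j)$ be a generic sequence of curves in $W$ of bounded gonality. Suppose that, for each $m$, almost all $f_j$ lift to $W(\varphi,m)$. Then $f_j^*\mathbb V^\varphi$ has constant period map for almost all $j$.*

This is a counterpart of the gonality theorems of Cadoret–Tamagawa [CT13], where the base is a curve, and of Brunebarbe [Bru20], where the level structure is full. The proof borrows three ideas. An Arakelov inequality produces many degenerations of bounded multiplicity, as in [HS88, LY26, Saj26]. Auxiliary sections vanishing along the boundary of a level cover are used as in [Nad89]. Gonality is handled through a diagonal, as in [BT16].

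The second step is a Torelli theorem. Let $X$ be a compact Riemann surface, and let $X_a\to X$ be the cover with group $H_1(X,\mathbb Z/\ell^a)$. For $\mu\in H^1(X,T_X)$, let $\theta_\mu$ be the operator on $H^1(X_a,\mathbb C)$ that is cup product with the pullback of $\mu$ on $H^{1,0}$ and zero on $H^{0,1}$. Write $\bar\theta_\mu$ for its complex conjugate.

Fix an embedding $\mathbb Q_\ell\hookrightarrow\mathbb C$. An isomorphism $\Phi$ between the maximal metabelian quotients of $\Pi_X$ and $\Pi_Y$ induces isomorphisms
$$\Phi_a^*\colon H^1(Y_a,\mathbb Z_\ell)\to H^1(X_a,\mathbb Z_\ell),$$
which we extend to complex coefficients.

**Theorem 1.4.** *Let $X,Y$ be compact Riemann surfaces of genus $g\ge2$, and let $\mu\in H^1(X,T_X)$ and $\nu\in H^1(Y,T_Y)$. Assume that $\theta_\mu\ne0$ on $H^1(X,\mathbb C)$, and that for all $a\ge0$*
$$\theta_\mu\Phi_a^*=\Phi_a^*\theta_\nu,\qquad \bar\theta_\mu\Phi_a^*=\Phi_a^*\bar\theta_\nu .\tag{1.1}$$
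*Then $\Phi_0^*=\pm u^*$ for an isomorphism $u\colon X\to Y$.*

The size of $\theta_\mu$ on cohomology twisted by a unitary character is a function on the character torus. It has exactly one discontinuity, at the origin. The position of the discontinuity forces the $\ell$-adic map $\Phi_0^*$ to be integral, and its shape recovers the Hodge norm.

### Outline

Section 2 collects three elementary lemmas. Section 3 shows that a generic sequence of curves cannot meet a small part of the boundary of a cover too often. Sections 4 and 5 prove Theorems 1.3 and 1.4. Section 6 combines them.

## 2. Generic sequences and orbits

In Sections 2–5 the ground field is $\mathbb C$.

**Lemma 2.1.** *For any sequence of curves in a variety, there is a unique irreducible closed subset that contains almost all of them and in which they are generic.*

*Proof.* The closed sets containing almost all the curves are stable under finite intersection, so there is a smallest one. If it were a union of two proper closed subsets, one of them would contain almost all the curves. ∎

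We call this subset the *closure* of the sequence. We freely discard a negligible set of indices and shrink the source curves. Genericity is preserved by restricting to a dense open subset, by lifting through a birational or finite surjective morphism of irreducible varieties, and by composing with a dominant morphism. Curves in a projective variety are extended to their smooth completions.

**Lemma 2.2.** *Let $L,L'$ be line bundles on a projective variety, with $L$ big. There is $c>0$ such that every generic sequence satisfies $\deg f_j^*L'\le c\deg f_j^*L$ for almost all $j$.*

*Proof.* For some $c$, the bundle $cL-L'$ has a nonzero section. It restricts nontrivially to almost all the curves. ∎

Let $\Lambda$ be a lattice and let $\Gamma\subset\operatorname{GL}(\Lambda)$ be trivial modulo $3$. Then $\Gamma$ is neat, so each of its cyclic subgroups has connected Zariski closure. Hence the Zariski closure $G$ of $\Gamma$ is connected, and every finite-index subgroup of $\Gamma$ is dense in $G$.

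**Lemma 2.3.** *Let $x\in\Lambda\otimes\mathbb Z_\ell$, let $\lambda\colon\Lambda\to\Lambda'$ be a map of lattices, and let $\delta>0$. Suppose that, for every $m$, the map $\lambda$ kills at least a fraction $\delta$ of the orbit $\Gamma x\subset\Lambda/\ell^m$. Then $\lambda$ vanishes on $G(\mathbb Q_\ell)x$.*

*Proof.* The $\ell$-adic closure $\bar\Gamma$ is a compact $\ell$-adic Lie group. The analytic function $\gamma\mapsto\lambda(\gamma x)$ vanishes on a subset of $\bar\Gamma$ of Haar measure at least $\delta$. It therefore vanishes on a coset of an open subgroup. Such a coset is Zariski dense in $G$. ∎

## 3. Counting sheets along a boundary stratum

Let $\bar W$ be a smooth projective variety of dimension $N$, and let $D=\sum D_i$ be a simple normal crossings divisor. A *stratum* is an irreducible component of the intersection of one or more $D_i$.

Let $\pi\colon\bar W_1\to\bar W$ be the normalization of $\bar W$ in a connected finite étale cover of $\bar W\setminus D$. Near $x\in\bar W$, the local fundamental group of $\bar W\setminus D$ is free abelian on the meridians of the $D_i$ through $x$. The points above $x$ correspond to its orbits on the sheets. Locally $\bar W_1$ is a finite quotient of a polydisc, so it is Cohen–Macaulay and $\pi$ is flat.

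Let $S$ be a stratum and let $Z$ be an open and closed subscheme of $\pi^{-1}(S)$. Then $Z$ is finite and flat over $S$. Its degree $\deg Z$ is the number of sheets that meet $Z$ above a given point of $S$.

**Proposition 3.1.** *Let $A$ be ample on $\bar W$ and let $\varepsilon>0$. There is $\delta>0$, independent of $\pi$ and $Z$, with the following property. If a generic sequence of nonconstant curves $f_j$ in $\bar W_1$ satisfies*
$$\#f_j^{-1}(Z)\ge\varepsilon\deg f_j^*\pi^*A$$
*for almost all $j$, then $\deg Z\ge\delta\deg\pi$.*

*Proof.* After rescaling $A$ and $\varepsilon$, we may assume that $A$ and all $A+D_i$ are very ample. Fix an integer $M>1/\varepsilon$. Let $D_1,\dots,D_c$ be the components containing $S$, and let $\mathcal I$ be the ideal of $S$. Write $Z_b$ for the part of the subscheme defined by $\mathcal I^b\mathcal O_{\bar W_1}$ that is supported on $Z$.

The sheaf $\mathcal I^a/\mathcal I^{a+1}$ is the sum of the bundles $\mathcal O_S(-\sum a_iD_i)$ with $a_i\ge0$ and $\sum a_i=a$. By flatness, $\mathcal O_{Z_{Mt}}$ has a filtration with at most $(Mt)^c$ graded pieces. Each has the form $\pi^*\mathcal O(-\sum a_iD_i)|_Z$ with $\sum a_i<Mt$.

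The divisor $MtA+\sum a_iD_i$ is base point free. So after twisting by $t\pi^*A$, each piece embeds in $(M+1)t\,\pi^*A|_Z$. As $t\to\infty$ this gives
$$h^0(Z_{Mt},t\pi^*A)\le (M+1)^N(A^{N-c}\cdot S)\deg Z\cdot t^N+o(t^N).$$
On the other hand, $h^0(\bar W_1,t\pi^*A)=\deg\pi\cdot A^Nt^N/N!+o(t^N)$. Put
$$\delta=\frac{A^N}{N!\,(M+1)^N(A^{N-c}\cdot S)}.$$

If $\deg Z<\delta\deg\pi$, then for some $t$ a nonzero section of $t\pi^*A$ vanishes on $Z_{Mt}$. Its pullback by $f_j$ is nonzero for almost all $j$. That pullback vanishes to order at least $Mt$ at each point of $f_j^{-1}(Z)$. Since $M\varepsilon>1$, it has more than $t\deg f_j^*\pi^*A$ zeros, which is impossible. ∎

## 4. Curves of bounded gonality in a tower

We prove Theorem 1.3. Let $d$ bound the gonalities, and suppose that the period map of $f_j^*\mathbb V^\varphi$ is nonconstant for almost all $j$.

### 4.1. Reductions

Replace $\mathbb V$ by $\mathbb V^\varphi$. This does not change the covers $W_m:=W(\varphi,m)$. Let $\Lambda=\mathbb V_w$, let $\Gamma$ be the monodromy group, and let $G$ be its Zariski closure. Then:

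$(*)$ *An element $\gamma\in G(\mathbb Q)$ that fixes $G(\mathbb Q_\ell)\varphi$ pointwise is the identity.*

Indeed, the normal algebraic subgroup generated by $\gamma$ is defined over $\mathbb Q$ and fixes $\varphi$. Its fixed space in the semisimple representation $\Lambda_{\mathbb Q}$ is a sum of isotypic components. By the definition of $\mathbb V^\varphi$, that space is all of $\Lambda_{\mathbb Q}$.

Consider the period map to the quotient of the period domain by the isometries of $\Lambda$ that are trivial modulo $3$. By [BBT23, Thm 1.1], it factors as a dominant morphism to a quasi-projective variety followed by a closed immersion. Replace $W$ by a resolution of that variety, moving the base point by parallel transport if necessary.

The curves remain generic, they still lift to the covers $W_m$, and they are nonconstant. The old monodromy group has finite index in the new one, so $G$ and $(*)$ are unchanged. *The period map of $W$ is now proper and birational onto its image.*

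Choose $m_j$, tending to infinity along the ultrafilter, and lifts $\tilde f_j\colon U_j\to W_{m_j}$. These determine compatible lifts to each $W_m$ for almost all $j$. Let $B_j$ be the completion of $U_j$, and choose a nonconstant map $p_j\colon B_j\to\mathbb P^1$ of degree at most $d$. Replacing $B_j$ by the smooth projective model of its image, we may assume that
$$(\tilde f_j,p_j)\colon U_j\to W_{m_j}\times\mathbb P^1\ \text{ is birational onto its image.}\tag{4.1}$$

Let $\bar W$ be a smooth projective compactification of $W$ with simple normal crossings boundary $D$, and let $A$ be ample on it. Enlarge $U_j$ to the full preimage of $W$ in $B_j$. Put
$$h_j=\deg f_j^*A>0,\qquad s_j=\#(B_j\setminus U_j),$$
and let $r_j$ be the number of ramification points of $p_j$ in $U_j$.

The local monodromies are unipotent. Let $L$ be the canonical extension of the Griffiths bundle $\bigotimes_p\det F^p$. It is big, because the period map is generically immersive [Bru20, Prop. 2.4]. The Arakelov inequality [Bru20, Thm 1.6] gives
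$$\deg f_j^*L\le c\,\big(2g(B_j)-2+s_j\big),$$
with $c$ depending only on the rank and Hodge length of $\mathbb V$. Riemann–Hurwitz gives $2g(B_j)-2\le d(r_j+s_j)$. By Lemma 2.2, there is $\varepsilon>0$ such that either $s_j\ge\varepsilon h_j$ for almost all $j$, or $r_j\ge\varepsilon h_j$ for almost all $j$. We exclude both cases.

### 4.2. Many points at infinity

Assume $s_j\ge\varepsilon h_j$. By Lemma 2.2 we have $\deg f_j^*D\le c'h_j$ for some $c'$. So at least half the points of $B_j\setminus U_j$ have multiplicity at most $2c'/\varepsilon$ in $f_j^*D$.

To each such point attach the smallest stratum $S$ containing its image, together with its multiplicities $e_i$ along the $D_i\supset S$. There are finitely many possible labels. Hence there are $\varepsilon'>0$ and one label $(S,(e_i))$ that occurs at $\varepsilon'h_j$ or more points, for almost all $j$.

Let $\gamma=\prod\gamma_i^{e_i}$, where the $\gamma_i$ are the meridians. This formula defines an element of the local fundamental group at every point of $S$, compatibly along $S$. It therefore defines a conjugacy class in $\Gamma$, which is the local monodromy of $f_j^*\mathbb V$ at the chosen points.

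This class is nontrivial. Otherwise the period map of $U_j$ would extend across a chosen point [Gri70, Thm 9.5], and by properness that point would map into $W$.

Fix $m$, and let $\pi$ be the normalization of $\bar W$ in $W_m$. The local groups are abelian, so $\gamma$ fixes either all or none of the sheets through a given point of $\pi^{-1}(S)$. The points of the first kind form an open and closed subset $Z$. Its degree is the number of fixed points of $\gamma$ on $\Gamma\varphi\subset\Lambda/\ell^m$.

The lift of $f_j$ sends every chosen point into $Z$. By Proposition 3.1, $\gamma$ fixes at least a fraction $\delta>0$ of the orbit, with $\delta$ independent of $m$. Lemma 2.3 with $\lambda=\gamma-1$ now contradicts $(*)$.

### 4.3. Many ramification points

Assume $r_j\ge\varepsilon h_j$. For each ramification point $b\in U_j$, the curve $U_j\times_{\mathbb P^1}U_j$ has a branch through $(b,b)$ other than the diagonal. This curve has at most $d$ components. So some nondiagonal component contains at least $\varepsilon h_j/d$ of the points $(b,b)$. Let $U_j'$ be its normalization, and call the points of $U_j'$ above these $(b,b)$ *marked*.

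Let $W'\subset W\times W$ be the closure of the sequence $U_j'\to W\times W$. It dominates both factors.

*The variety $W'$ is not contained in the diagonal.* Otherwise the two maps $U_j'\to W$ would agree for almost all $j$. Their lifts to $W_{m_j}$ agree at a marked point, so they would agree everywhere. By (4.1), the two projections $U_j'\to U_j$ would then be equal, contrary to the choice of $U'_j$.

Resolve the closure of $W'$ in $\bar W\times\bar W$ to get a smooth projective variety $\bar W'$. Arrange that the preimage of the diagonal and the preimage of the complement of $W\times W$ are unions of components of a simple normal crossings divisor $D'$. Let $V\subset\bar W'$ be the preimage of $W\times W$.

The curves lift to a generic sequence in $\bar W'$. By Lemma 2.2, their degrees with respect to an ample bundle are $O(h_j)$. Hence there are $\varepsilon'>0$ and a component $S$ of $D'$, lying over the diagonal and meeting $V$, that receives at least $\varepsilon'h_j$ marked points for almost all $j$.

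Pull $W_m\times W_m$ back to $V$, and let $V_m$ be the connected component containing the lifts of almost all $U_j'$. The $V_m$ form a tower. Let $\pi$ be the normalization of $\bar W'$ in $V_m$.

Above $S\cap V$, the locus where the two coordinates in $W_m$ agree is open and closed. Let $Z$ be its closure. The meridian of $S$ acts trivially on the sheets, so $\pi^{-1}(S)$ is normal, and $Z$ is open and closed in it. The marked points on $S$ lift into $Z$. Proposition 3.1 gives
$$\deg Z\ge\delta\deg\pi,\tag{4.2}$$
with $\delta>0$ independent of $m$.

Choose $s\in S\cap V$, and move the base point so that $s$ lies over $(w,w)$. Let $\Gamma'\subset\Gamma\times\Gamma$ be the monodromy group of $V$. By compactness there are $\varphi_1,\varphi_2\in\bar\Gamma\varphi$ such that, for every $m$, the fibre of $V_m$ at $s$ is the orbit $\Gamma'(\varphi_1,\varphi_2)$ modulo $\ell^m$.

By (4.2) and Lemma 2.3 with $\lambda(x,y)=x-y$, the orbit $\Gamma'(\varphi_1,\varphi_2)$ lies in the diagonal. Thus $\varphi_1=\varphi_2$, and for $(\gamma_1,\gamma_2),(\eta_1,\eta_2)\in\Gamma'$ we have
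$$\gamma_1\eta_1\varphi_1=\gamma_2\eta_2\varphi_1=\gamma_2\eta_1\varphi_1 .$$
Since $V$ dominates $W$, the elements $\eta_1$ range over a finite-index subgroup of $\Gamma$, which is dense in $G$. So $\gamma_1^{-1}\gamma_2$ fixes $G(\mathbb Q_\ell)\varphi$ pointwise, and $\gamma_1=\gamma_2$ by $(*)$.

The identity of $\Lambda$ therefore extends to a flat isomorphism between the two pullbacks of $\mathbb V$ to $V$. It respects the Hodge structures at $s$. By the theorem of the fixed part [Sch73, §7], it respects them everywhere. Hence the two period maps on $V$ coincide.

The period map of $W$ is birational onto its image, and $W'$ dominates both factors. So $W'$ lies in the diagonal. This contradiction proves Theorem 1.3. ∎

## 5. A Torelli theorem for abelian covers

### 5.1. A function on the character torus

Identify $H^1(X,\mathbb R)$ with the real harmonic forms. Identify $T_X^{\mathrm{ch}}=H^1(X,\mathbb R)/H^1(X,\mathbb Z)$ with the group of unitary characters of $\pi_1(X)$. Smooth $(1,0)$-forms carry the norm $\|\beta\|^2=i\int\beta\wedge\bar\beta$.

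Represent $\mu$ by a smooth Beltrami differential, and put
$$q(\beta,\beta')=\int_X(\mu\lrcorner\beta)\wedge\beta'.$$
This is a symmetric, $L^2$-continuous bilinear form on $(1,0)$-forms. Its restriction $q_0$ to $H^{1,0}(X)$ is nonzero exactly when $\theta_\mu\neq0$ on $H^1(X,\mathbb C)$.

For $v\in H^1(X,\mathbb R)$, let $E_v$ be the space of smooth $(1,0)$-forms satisfying
$$d\beta+2\pi i\,v\wedge\beta=0.\tag{5.1}$$
Multiplication by $\exp(2\pi i\int v)$ identifies $E_v$ with the holomorphic one-forms on the universal cover that transform by the character $v$. By Riemann–Roch, $\dim E_v=g-1$ when this character is nontrivial. Define
$$F_X(v)=\sum_{i,i'}|q(\beta_i,\beta'_{i'})|^2,$$
where $(\beta_i)$ and $(\beta'_{i'})$ are orthonormal bases of $E_v$ and $E_{-v}$. This is a function on $T_X^{\mathrm{ch}}$.

The symmetry of $q$ says that $\bar\theta_\mu$ is the adjoint of $\theta_\mu$, on $X$ and on every $X_a$. Passing to $X_a$ multiplies both $q$ and the squared norm by the degree of the cover. Therefore, for every character $\chi$ of order dividing $\ell^a$,
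$$F_X(\chi)=\operatorname{tr}\big(\bar\theta_\mu\theta_\mu\mid H^1(X_a,\mathbb C)_\chi\big),\tag{5.2}$$
where the subscript denotes the $\chi$-eigenspace of the deck group.

Write $H_X(v)=\|v^{1,0}\|^2=\frac12\int v\wedge *v$ for the Hodge norm.

**Proposition 5.1.** *The function $F_X$ is continuous on $T_X^{\mathrm{ch}}\setminus\{0\}$. For $v\ne0$ and $\alpha=v^{1,0}$, the limit $F_X^0(v)=\lim_{t\to0^+}F_X(tv)$ exists, and*
$$F^0_X(v)=\|q_0\|^2-\frac{2\,\|q_0(\alpha,\cdot)\|^2}{H_X(v)}+\frac{|q_0(\alpha,\alpha)|^2}{H_X(v)^2},\tag{5.3}$$
*with Hilbert–Schmidt norms. If $q_0\ne0$, then $F_X$ has no limit at $0$, and the reduced denominator of the rational function $F_X^0$ is a positive power of $H_X$.*

*Proof.* Let $v_j\to v$, and let $\beta_j\in E_{v_j}$ be unit vectors. Equation (5.1) is elliptic, so the $\beta_j$ are bounded in the first Sobolev norm. A subsequence therefore converges in $L^2$ to an element of $E_v$. Away from the trivial character the dimension is constant, so orthonormal bases subconverge to orthonormal bases. This proves continuity.

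Now take $v_j=t_jv$ with $t_j\to0$ and $t_j\ne0$. Integrating (5.1) gives $\int v\wedge\beta_j=0$. So every limit lies in the hyperplane $\alpha^\perp\subset H^{1,0}(X)$. This hyperplane has dimension $g-1$, so both $E_{tv}$ and $E_{-tv}$ converge to it. Thus $F_X^0(v)=\|q_0|_{\alpha^\perp}\|^2$. Writing $q_0$ in an orthonormal basis that begins with $\alpha/\|\alpha\|$ gives (5.3).

Suppose $q_0\neq0$. By Takagi's factorization, there is an orthonormal basis $e_1,\dots,e_g$ in which $q_0$ is diagonal with entries $s_1\ge s_2\ge\dots\ge0$, where $s_1>0$. At $\alpha=e_i$ the value of (5.3) is $\|q_0\|^2-s_i^2$. If $s_1=s_2$, the value at $\alpha=e_1+ie_2$ is $\|q_0\|^2-2s_1^2$. In all cases $F_X^0$ is nonconstant, so $F_X$ has no limit at $0$.

Being nonconstant and homogeneous of degree zero, $F_X^0$ is not a polynomial. The positive definite form $H_X$ is irreducible over $\mathbb R$, and the last assertion follows. ∎

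### 5.2. Proof of Theorem 1.4

Put $\varphi=\Phi_0^*$, and define $F_Y$ using $\nu$. By (1.1) we have $\theta_\nu\ne0$ on $H^1(Y,\mathbb C)$, so Proposition 5.1 applies to both curves.

The $\ell$-power torsion of $T_Y^{\mathrm{ch}}$ is $H^1(Y,\mathbb Z_\ell)\otimes\mathbb Q_\ell/\mathbb Z_\ell$, and $\varphi$ maps it isomorphically onto that of $T_X^{\mathrm{ch}}$. The map $\Phi_a^*$ carries the $\psi$-eigenspace onto the $\varphi(\psi)$-eigenspace. So (1.1) and (5.2) give
$$F_Y(\psi)=F_X(\varphi(\psi))\qquad\text{for all }\psi\text{ of }\ell\text{-power order}.\tag{5.4}$$

*Step 1: $\varphi$ is integral.* Let $C\subset T_Y^{\mathrm{ch}}\times T_X^{\mathrm{ch}}$ be the closure of the set of pairs $(\psi,\varphi(\psi))$. That set is a divisible group, so $C$ is a subtorus. It surjects onto both factors.

The set $C^\circ$ of points of $C$ with both coordinates nonzero is open and dense in $C$. By (5.4) and continuity, $F_Y(\psi)=F_X(\chi)$ for all $(\psi,\chi)\in C^\circ$.

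Suppose that $(0,\kappa)\in C$ with $\kappa\ne0$. Then $F_X(\chi+\kappa)=F_X(\chi)$ for a dense set of $\chi$, and hence for all $\chi\notin\{0,-\kappa\}$. So $F_X$ has the limit $F_X(\kappa)$ at $0$, contrary to Proposition 5.1. The same argument excludes nonzero points $(\kappa,0)$.

Thus $C$ is the graph of an isomorphism of tori. It comes from an isomorphism $H^1(Y,\mathbb Z)\to H^1(X,\mathbb Z)$ that agrees with $\varphi$ modulo every power of $\ell$. We denote this integral map by $\varphi$ as well.

*Step 2: $\varphi$ scales the Hodge norm.* We now have $F_Y=F_X\circ\varphi$ away from $0$, and so $F_Y^0=F_X^0\circ\varphi$. Comparing reduced denominators gives $H_X\circ\varphi=cH_Y$ for some $c>0$.

*Step 3: $\varphi$ respects the polarized Hodge structures.* Let $P$ be the maximal metabelian quotient of $\Pi_X$. The kernel of the commutator map
$$\textstyle\bigwedge^2H_1(X,\mathbb Z_\ell)\to[P,P]/[P,[P,P]]$$
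is spanned by the cup product form, and the same holds for $Y$. So $\varphi$ multiplies the cup product by an $\ell$-adic unit $\epsilon$. Since $\varphi$ is an isomorphism of unimodular lattices, $\epsilon=\pm1$.

Together with Step 2 this gives $\varphi^{-1}\circ *\circ\varphi=\epsilon c\,*$. Squaring shows that $c=1$.

If $\epsilon=-1$, then $\varphi$ maps $H^{0,1}(Y)$ onto $H^{1,0}(X)$. Since $\theta_\nu$ kills $H^{0,1}(Y)$, equation (1.1) would force $\theta_\mu=0$ on $H^1(X,\mathbb C)$. Hence $\epsilon=1$, and $\varphi$ is an isomorphism of polarized integral Hodge structures. The classical Torelli theorem gives $\varphi=\pm u^*$. ∎

## 6. Proofs of Theorems 1.1 and 1.2

We use Serre's rigidity lemma: an automorphism of a projective curve of genus at least $2$ that acts trivially on $H_1(\,\cdot\,,\mathbb Z/\ell^2)$ is the identity.

### 6.1. Projective curves

**Proposition 6.1.** *There is $n=n(g,d,\ell)\ge2$ with the following property. Let $K,X,Y$ be as in Theorem 1.1, and let $\alpha\colon Q_n(X)\to Q_n(Y)$ be an equivariant outer isomorphism. Then $\alpha$ acts on $H_1(\,\cdot\,,\mathbb Z/\ell^2)$ as $\pm u_*$ for some isomorphism $u\colon X_{\bar K}\to Y_{\bar K}$.*

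*Proof.* Suppose that there is a counterexample $(K^j,X^j,Y^j,\alpha^j)$ of level $j$ for every $j\ge2$.

We may extend the constants to $\bar k$, descend to a countable algebraically closed subfield, and embed that field in $\mathbb C$. So assume $k=\mathbb C$. A counterexample remains one after a finite extension of $K^j$. After extensions of bounded degree, which keep the gonalities bounded, each curve has a rational point and a level $3$ structure.

*Step 1: the tower.* Let $\mathcal M$ be the fine moduli space of pointed curves of genus $g$ with level $3$ structure. Each pair gives a map $U_j\to\mathcal M^2$, where $\mathbb C(U_j)=K^j$. After shrinking $U_j$, choose a nowhere vanishing vector field on it. This lifts the map to a curve $f_j$ in the total space of the tangent bundle of $\mathcal M^2$.

Let $W$ be the smooth locus of the closure of $(f_j)$. A point of $W$ determines curves $X,Y$ and classes $\mu\in H^1(X,T_X)$ and $\nu\in H^1(Y,T_Y)$. The Jacobian of $X^j$ is nonisotrivial by the Torelli theorem. So, after shrinking $W$, we may assume that $\theta_\mu\ne0$ on $H^1(X,\mathbb C)$ at every point of $W$.

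The outer isomorphisms $Q_m(X)\to Q_m(Y)$ form a finite étale cover of $W$. For $j\ge m$, the isomorphism $\alpha^j$ lifts $f_j$ to this cover. Let $I_m$ be the connected component that contains almost all these lifts. The $I_m$ form a tower with surjective transition maps.

Take any $w\in W$ and any point of $I_2$ above it, and extend that point to a compatible system in the tower. By compactness, the system is represented by an isomorphism $\Phi$ between the maximal metabelian quotients of $\Pi_X$ and $\Pi_Y$.

*Step 2: $\Phi$ satisfies (1.1).* Fix $a$. Because the curves are pointed, the covers $X_a$ and $Y_a$ form smooth projective families over $\mathcal M^2$. Let $\mathbb V$ be the variation with fibres $\operatorname{Hom}(H^1(Y_a),H^1(X_a))$, and put $\varphi=\Phi_a^*\in\mathbb V_w\otimes\mathbb Z_\ell$. Let $W^\sharp\to W$ be the connected cover that trivializes $\mathbb V/3$, with a base point above $w$.

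For $m\ge a$, an outer isomorphism of level $m$ determines the map on $H^1(Y_a,\mathbb Z/\ell^m)$ up to a deck transformation of $Y_a\to Y$. So the orbit of $\varphi$ modulo $\ell^m$ under $\pi_1(I_m)$ has at most $\ell^{2ga}$ elements. It follows that $I_m$ has a cover, of degree bounded independently of $m$, that maps to $W^\sharp(\varphi,m)$ over $W$.

Choose $m_j\to\infty$ along the ultrafilter such that $f_j$ lifts to $I_{m_j}$. Then connected étale covers of the $U_j$, of bounded degree, lift to $W^\sharp(\varphi,m_j)$. They form a generic sequence of bounded gonality in $W^\sharp$. By Theorem 1.3, the period map of $\mathbb V^\varphi$ is constant on almost all of them.

Consider the endomorphism $\xi\mapsto\theta_\mu\xi-\xi\theta_\nu$ of the bundle $\operatorname{Gr}_F\mathbb V$ on $W^\sharp$. This endomorphism and the subbundle $\operatorname{Gr}_F\mathbb V^\varphi$ are algebraic. Along each of our curves, the endomorphism is the derivative of the period map in the direction of the chosen vector field. So it kills $\operatorname{Gr}_F\mathbb V^\varphi$ along almost all the curves. By genericity, it does so on all of $W^\sharp$.

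The fibre $\mathbb V^\varphi_w$ is a sub-Hodge structure, so every $\xi\in\mathbb V_w^\varphi\otimes\mathbb C$ satisfies $\theta_\mu\xi=\xi\theta_\nu$. This space is stable under complex conjugation, so also $\bar\theta_\mu\xi=\xi\bar\theta_\nu$. Through the embedding $\mathbb Q_\ell\hookrightarrow\mathbb C$, it contains $\varphi$. This proves (1.1).

*Step 3: conclusion.* By Theorem 1.4, every point of $I_2$ acts on $H_1(\,\cdot\,,\mathbb Z/\ell^2)$ as $\pm u_*$ for some isomorphism $u\colon X\to Y$. For almost all $j$, this applies to $\alpha^j$ at every point of $U_j$.

The scheme of isomorphisms between the two families is finite over $U_j$, and the condition $u_*=\pm\alpha^j$ is open and closed on it. The resulting subscheme surjects onto $U_j$, so it has a point over $\overline{K^j}$. This contradicts the choice of the counterexample. ∎

*Proof of Theorem 1.1.* Take $u$ as in Proposition 6.1. Since $\alpha$ is equivariant, $u$ and each of its Galois conjugates act in the same way on $H_1(\,\cdot\,,\mathbb Z/\ell^2)$. By rigidity they are equal, so $u$ is defined over $K$. ∎

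### 6.2. Hyperbolic curves

*Proof of Theorem 1.2.* Let $X'$ and $Y'$ be the smooth completions of the covers of $X_{\bar K}$ and $Y_{\bar K}$ with groups $R_m(X)$ and $R_m(Y)$.

We may enlarge $m$, and the inertia groups of the punctures are infinite in $\Pi_X$. So we may assume that these covers are ramified over every puncture and have genus $g'\ge2$. Here $g'$ depends only on $g,r,m,\ell$. The curve $X_{\bar K}$ is the complement of the branch locus in $X'/R_m(X)$, so $X'$ is nonisotrivial.

*Step 1: passing to the covers.* Let $n'\ge2$ be an integer, to be fixed below. The group $\Pi_{X'}$ is the quotient of $P_m$ by the closed normal subgroup generated by its intersections with the inertia groups of the punctures. Choose $n\ge m$ so that $P_n$ dies in $Q_{n'}(X')$. This choice depends only on $n',g,r,m,\ell$.

Let $\alpha\colon R_n(X)\to R_n(Y)$ represent an equivariant peripheral outer isomorphism. It induces isomorphisms
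$$\bar\alpha\colon R_m(X)\to R_m(Y),\qquad \alpha'\colon Q_{n'}(X')\to Q_{n'}(Y').$$

Over an extension $K_1/K$ of degree bounded in terms of $(g,r)$, both $X$ and $Y$ have rational points. These points give actions of $G_{K_1}$ on $\Pi_X$ and $\Pi_Y$, and models of $X'$ and $Y'$ over $K_1$.

The outer class of $\alpha$ splits into at most $|R_m(Y)|$ classes under conjugation by the kernel of $R_n(Y)\to R_m(Y)$, and $G_{K_1}$ permutes them. So $\alpha'$ becomes an equivariant outer isomorphism over a further extension of degree at most $|R_m(Y)|$. That field has gonality at most some $d'$ depending only on $g,r,d,m,\ell$. Take $n'=n(g',d',\ell)$ from Proposition 6.1.

We obtain an isomorphism $u\colon X'\to Y'$ over $\bar K$ and a sign $\epsilon$ such that $u_*=\epsilon\alpha'$ on $H_1(\,\cdot\,,\mathbb Z/\ell^2)$.

*Step 2: descent.* For $\gamma\in R_m(X)$, the automorphisms $u\gamma u^{-1}$ and $\bar\alpha(\gamma)$ of $Y'$ have the same action on $H_1(Y',\mathbb Z/\ell^2)$. By rigidity they are equal. So $u$ descends to an isomorphism of the quotient curves that preserves the branch loci. This is an isomorphism $v\colon X_{\bar K}\to Y_{\bar K}$ that induces the outer class of $\bar\alpha$.

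Let $\sigma\in G_K$. By equivariance, $\sigma$ has lifts $\sigma_X$ and $\sigma_Y$ to the arithmetic fundamental groups whose conjugation actions are intertwined by $\alpha$. These lifts act $\sigma$-semilinearly on $X'$ and $Y'$. The $\bar K$-isomorphism $\sigma_Yu\sigma_X^{-1}$ again acts as $\epsilon\alpha'$ on $H_1(\,\cdot\,,\mathbb Z/\ell^2)$, so it equals $u$. Hence $v$ is Galois invariant and is defined over $K$. ∎
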